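\documentclass[a4paper]{amsart}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\SLE}{\mathrm{SLE}}

\begin{document}
\title[Boundary-touching contour lines]{Boundary-touching contour lines of the discrete Gaussian free field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the discrete Gaussian free field on the triangular lattice with boundary values $a$ and $-b$ on two complementary arcs. Let $\lambda=\sqrt{\pi/8}$. We show that the contour line converges uniformly to $\SLE_4(b/\lambda-1;a/\lambda-1)$ in the whole range $a,b>-\lambda$. Schramm and Sheffield proved this for $a,b\geq\lambda$. For the field with zero boundary values, we show that the critical height for percolation to the boundary equals $\lambda$, that crossing probabilities have conformally invariant limits at every height, and that the contour lines reaching the boundary converge to a two-valued set.
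\end{abstract}

\maketitle

\section{Introduction}

A \emph{lattice domain} $D$ is the interior of a simple closed polygon drawn on a triangular lattice of some mesh. The discrete Gaussian free field (GFF) $\varphi$ takes prescribed values on the vertices of $\partial D$, and on the interior vertices it has a density proportional to
\[
\exp\Big(-\frac{1}{2\sqrt3}\sum_{\{v,w\}\text{ edge}}(\varphi(v)-\varphi(w))^2\Big).
\]
A \emph{marked domain} $(D,F)$ is a lattice domain with a conformal map $F$ onto the upper half-plane $\HH$. Its \emph{size} is the distance from $F^{-1}(i)$ to $\partial D$, counted in meshes. We call $(D_n,F_n)$ an \emph{approximating sequence} if the meshes tend to $0$ and $F_n^{-1}$ converges locally uniformly to a conformal map from $\HH$ onto a domain $D$. Up to similarities, every sequence of marked domains with sizes tending to infinity has such a subsequence. No regularity of $\partial D$ is required.

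Unless stated otherwise, lattice objects are drawn in $\overline\HH$ by means of $F_n$, and boundary values are given by a function on $\R$ that is constant on each of finitely many intervals. The fields $\varphi_n$ on $D_n$ converge in law, as distributions, to the continuum GFF $\Phi$. Uniform convergence of curves (up to parametrisation) and Hausdorff convergence of sets refer to the spherical metric on $\overline\HH\cup\{\infty\}$.

Take the boundary values $a$ on $\partial_+=(0,\infty)$ and $-b$ on $\partial_-=(-\infty,0)$. Give the colour $\pm$ to the vertices of $\partial_\pm$, whatever the signs of $a$ and $b$, and colour the interior vertices by the sign of $\varphi_n$. The \emph{contour line} $\gamma_n$ is the path on the dual lattice that separates the two colours and runs from $0$ to $\infty$. Put $\lambda=\sqrt{\pi/8}$. For $a,b>-\lambda$ the field $\Phi$ has a level line $\gamma$, which is an $\SLE_4(b/\lambda-1;a/\lambda-1)$. It touches $\partial_+$ when $a<\lambda$ and $\partial_-$ when $b<\lambda$.

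Schramm and Sheffield \cite{SS09,SS13} proved that $\gamma_n$ converges uniformly to this SLE when $a,b\geq\lambda$, that is, when the limit avoids the boundary. For $a,b$ above a non-explicit negative constant they obtained a weaker convergence, that of the Loewner driving functions. This leaves out part of the range. It also does not say whether $\gamma_n$ touches the boundary where $\gamma$ does, which is what matters for percolation.

Percolation of the level sets of the zero-boundary field has mostly been studied on the square lattice. Ding, Wirth and Wu \cite{DWW} showed that at height $0$ the crossing probability of a rectangle stays away from $0$ and $1$, and predicted a limit described by $\SLE_4(-1;-1)$. Drewitz, Elias, Pr\'evost, Tykesson and Viklund \cite{DEPTV} showed that the critical height for percolation to the boundary of a disc lies in $(0,2\lambda]$. Aru, Lupu and Sep\'ulveda \cite{ALS23} conjectured a scaling limit for the sign clusters, whose first step is the convergence of the contour lines reaching the boundary to the two-valued set $\mathbb A_{-\lambda,\lambda}$. Recent estimates on one-arm events and on two-sided level sets are in \cite{BGL,FX}. Limits of level sets are known on the cable graph \cite{ALS20b}, but they differ from the discrete ones. We will prove the following.

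\begin{thm}\label{ThmLine}
For all $a,b>-\lambda$ and every approximating sequence, $(\varphi_n,\gamma_n)$ converges in law to $(\Phi,\gamma)$, with the uniform topology on curves.
\end{thm}

\begin{thm}\label{ThmPerc}
Consider an approximating sequence with zero boundary values. Let $E_n^{h}$ be the set of interior vertices where $\varphi_n>h$.
\begin{enumerate}
\item Let $B\subset\HH$ be a closed disc. The probability that $E_n^h$ joins $B$ to a neighbour of the boundary has a positive lower limit if $h<\lambda$, and tends to $0$ if $h\geq\lambda$.
\item Let $x,y>0$. The probability that $E_n^h$ joins a neighbour of $(0,x)$ to a neighbour of $(-\infty,-y)$ converges. The limit is $0$ if $h\geq\lambda$ and $1$ if $h\leq-\lambda$. If $|h|<\lambda$, it is the probability that $\SLE_4(h/\lambda-1;-h/\lambda-1)$ hits $(-\infty,-y)$ before $(x,\infty)$.
\item Let $|h|<\lambda$. The union of the boundary and of the contour lines at height $h$ that reach a triangle touching the boundary converges in law, jointly with the field and for the Hausdorff distance, to the two-valued set $\mathbb A_{h-\lambda,h+\lambda}$ of $\Phi$.
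\end{enumerate}
\end{thm}

Thus the critical height is $\sqrt{\pi/8}$. We use the self-duality of the triangular lattice, and we make no claim for nearest-neighbour percolation on $\mathbb Z^2$.

The scheme of the proof comes from Lupu's computation of the critical intensity for loop percolation on the half-plane \cite{Lupu16b}. There, finitely many macroscopic paths of a Poisson ensemble produce crossings at one large scale. These crossings are glued by planarity, and a renormalisation carries the estimate to all scales, so that no rate of convergence is needed. Our Poisson paths are the boundary excursions attached to the field $\varphi_n+\lambda$. Two things have to be added. First, $\varphi_n$ is not positive along these excursions, and we show in Section \ref{SecBulk} that their crossings are nevertheless accompanied by positive ones. Second, the crossing probabilities do not tend to $1$, so in Section \ref{SecBoundary} the block construction of \cite{Lupu16b} is replaced by an induction over the scales near the boundary. The theorems are proved in Section \ref{SecConv}.

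We take as an input the case $a=b=\lambda$ of Theorem \ref{ThmLine}, which is \cite[Theorem 1.1]{SS13}. We also use the following facts from \cite{MS16,WW17}. For $a,b>-\lambda$, the level line $\gamma$ is a measurable function of $\Phi$. It is a simple curve from $0$ to $\infty$, it spends no time interval in $\R$, and it a.s. avoids any given point of $\R\setminus\{0\}$. Given $\gamma$, the field in each component of $\HH\setminus\gamma$ is a GFF, with value $\pm\lambda$ on the side of $\gamma$ facing $\partial_\pm$ and unchanged values on $\R$. For constant boundary values in $(-\lambda,\lambda)$, level lines with the same starting point agree until their targets are separated. Finally, $\mathbb A_{h-\lambda,h+\lambda}$ is the closure of the union of the level lines at height $h$ between the points of a countable dense subset of the boundary \cite[Lemma 3.6]{AS18}. Given this set and its labels, the field in each complementary component is a GFF with constant boundary value $h-\lambda$ or $h+\lambda$.

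\section{Cable graph and excursions}\label{SecCable}

A lattice path is \emph{positive} (\emph{negative}) if the field is positive (negative) at each of its vertices that is not on the boundary. Displacements of one mesh are ignored when we use planar duality. The $r$-neighbourhood of a set $V$ is denoted $V^r$, and
\[
A(x;s,t):=\{z\in\overline\HH: s\leq|z-x|\leq t\}.
\]
We use freely the usual consequences of the invariance principle and of the Beurling and Koebe estimates (see e.g. \cite[Section 5]{LSW04}). Along an approximating sequence, connected subsets of $\overline{D_n}$ whose diameter is a bounded number of meshes have uniformly small images. The image of the random walk stopped on $\partial D_n$ converges to a time-changed Brownian motion, uniformly in the starting point. Green's functions converge, also after the removal of converging sets that are connected to the boundary.

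The \emph{cable field} $\tilde\varphi_n$ is obtained by interpolating $\varphi_n$ along the edges by independent Brownian bridges \cite{Lupu16a}. The vertices on a path of $\{\tilde\varphi_n>0\}$ form a positive path.

Two sequences of laws are \emph{contiguous} if the same sequences of events have probability tending to $0$ under both. Their limits along a common subsequence are then mutually absolutely continuous.

\begin{lemma}\label{LemContig}
The following laws of cable fields are contiguous.
\begin{enumerate}
\item Those of $\tilde\varphi_n$ and $\tilde\varphi_n+tf$, for $f$ smooth and compactly supported. Their total variation distance is $O(t)$, uniformly in large $n$.
\item The restrictions to a compact subset of $\HH\cup I$ of two fields on $D_n$ whose boundary values agree on the open interval $I$.
\item The restrictions to a compact subset of $D\cap D'$, in the original plane, of the fields of two approximating sequences on the same lattices, with limits $D$ and $D'$.
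\end{enumerate}
\end{lemma}

\begin{proof}
By the Cameron--Martin formula, a shift that vanishes on the boundary and has bounded Dirichlet energy gives contiguous laws, with total variation distance at most the square root of the energy. This proves (1).

In (2) the fields differ by a bounded discrete harmonic function $g$ vanishing on $I$. Let $\chi$ be smooth, compactly supported in $\HH\cup I$ and equal to $1$ near the given compact set. Summation by parts shows that the energy of $\chi g$ is a constant times
\[
\sum_{\{v,w\}}g(v)g(w)(\chi(v)-\chi(w))^2.
\]
For large $n$, edges with an end on the boundary contribute $0$. By Koebe's estimate the others contribute at most a constant times the area of a neighbourhood of the support of $\chi$.

For (3), take an open neighbourhood $W$ of the compact set, relatively compact in $D\cap D'$. In $W$ each field is a zero-boundary field plus an independent harmonic function, whose supremum on compact subsets is tight. After multiplication by a cutoff, this function has tight energy.
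\end{proof}

Let $\mu_n$ be the measure on excursions of the cable Brownian motion from $\partial D_n$ to $\partial D_n$. It is invariant under time reversal. On the vertices, an excursion starts along an edge from the boundary, with mass equal to the conductance, and then moves as a random walk. We use the isomorphism of \cite{Lupu16a} in the form given in \cite[Section 2]{ALS20b}. Let $u>0$. Take a cable loop soup of intensity $\frac12$, independent uniform signs for its clusters, and an independent Poisson ensemble $\Xi_n$ of intensity $\frac{u^2}{2}\mu_n$. Let $\ell$ be the total occupation field. Put $\psi=\sqrt{2\ell}$ on the excursions and on the loop clusters that they meet. On the other clusters put $\psi=\pm\sqrt{2\ell}$, according to their signs. Then $\psi$ is the cable field with boundary value $u$.

In particular $\psi>0$ on the edges traversed by $\Xi_n$, and \emph{adding an excursion does not decrease $\psi$ anywhere}. One passes from $u$ to $u'>u$ by adding an independent Poisson ensemble of intensity $\frac12(u'^2-u^2)\mu_n$. We call this \emph{sprinkling}.

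Let $\mathcal E(x,s)$ be the set of excursions from $(-\infty,x)$ to $(x,\infty)$ that stay in $A(x;\frac54s,\frac74s)$ and visit the disc $B(x+\frac32is,\frac s8)$.

\begin{lemma}\label{LemExc}
There is a universal $c_1>0$ such that $c_1\leq\mu_n(\mathcal E(x,s))\leq c_1^{-1}$ for $n$ large. For $r>0$, the mass of the excursions of $\mathcal E(x,s)$ that visit $\{\Im z<d\}$ at distance more than $r$ from both of their ends tends to $0$ as $n\to\infty$ and then $d\to0$.
\end{lemma}

\begin{proof}
Let $B$ be the disc above. The mass of the excursions visiting $B$ is the effective conductance from $B$ to the boundary, which gives the upper bound. Let $B'$ be the concentric disc of radius $s/5$. Cut an excursion at its first visit to $B$ and reverse the first part. The mass of the reversed parts, stopped on leaving $B'$, is the conductance from $B$ to $\partial B'$, which is bounded below. From $\partial B'$, the walk has a probability bounded below to leave the half-annulus through its left real side without touching $B$. The second part is a random walk, and it leaves through the right real side with probability bounded below.

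Every point of an excursion visiting $B$ comes after its first visit or before its last visit to $B$. A walk started in $\{\Im z<d\}$ is stopped before moving by $r$ with probability close to $1$. The last claim follows by the Markov property and time reversal.
\end{proof}

\begin{lemma}\label{LemBarrier}
\begin{enumerate}
\item Let $\zeta$ be a curve in $\HH$ and $\varepsilon>0$. The probability that $\{\tilde\varphi_n>-M\}$ contains a path at uniform distance at most $\varepsilon$ from $\zeta$ tends to $1$ as $n\to\infty$ and then $M\to\infty$.
\item Suppose the boundary value is a positive constant near $x\in\R$, and let $r>0$. The probability that $\{\tilde\varphi_n>0\}\cap B(x,r)$ contains a path from $\R$ to $\{\Im z=d\}$ tends to $1$ as $n\to\infty$ and then $d\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For large $M$, the field $\tilde\varphi_n+M$ dominates $\psi$ with $u=M/2$. The excursions that visit a small disc around the starting point of $\zeta$ and then follow $\zeta$ have mass bounded below.

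(2) By Lemma \ref{LemContig}(2) we may assume that the boundary value is constant. The sets $\mathcal E(x,2^{-j})$ are disjoint. So $\Xi_n$ meets them independently, each with probability bounded below for large $n$.
\end{proof}

The next lemma is contained in \cite[Sections 4 and 5]{ALS20b}, where it is written for the square lattice. We recall the argument.

\begin{lemma}\label{LemFPS}
Let $D$ be a disc and $a=b=\lambda$. Let $\mathcal A_n$ be the union of $\partial D_n$ and of the closed cluster of $\partial_+$ in $\{\tilde\varphi_n>-\lambda\}$. In every subsequential limit $(\Phi,\mathcal A)$ of $(\varphi_n,\mathcal A_n)$, the set $\mathcal A$ avoids the component of $\HH\setminus\gamma$ adjacent to $\partial_-$.
\end{lemma}

\begin{proof}
Let $\nu_n=(\varphi_n+\lambda)1_{\mathcal A_n}\geq0$. By the strong Markov property \cite{Lupu16a}, given $(\mathcal A_n,\nu_n)$, the field $\varphi_n+\lambda-\nu_n$ is a zero-boundary GFF off $\mathcal A_n$. In particular $\E\nu_n\leq2\lambda$, so the measures $\nu_n$ are tight. Since $\mathcal A_n$ is connected, the Green's functions of its complement converge along with it. In the limit, $\Phi+\lambda$ is the sum of a positive measure carried by $\mathcal A$ and of a field that is conditionally a zero-boundary GFF off $\mathcal A$. This property characterises the first passage set of level $-\lambda$ \cite[Section 4]{ALS20a}, whose boundary seen from $\partial_-$ is $\gamma$ \cite[Section 5]{ALS20b}.
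\end{proof}

\section{Crossings in the bulk}\label{SecBulk}

A \emph{quad} $Q$ is a closed Jordan domain with two disjoint marked boundary arcs. A \emph{crossing} is a path in $Q$ joining these arcs. An \emph{$\varepsilon$-crossing} is a path in $Q^\varepsilon$ joining their $\varepsilon$-neighbourhoods. We say that $Q$ is \emph{crossed} if it has a positive crossing or a crossing in $\{\tilde\varphi_n>-\lambda\}$. A quad is \emph{rational} if, in the original plane, it is a polygon with rational vertices and rational marked arcs.

From now on the fields are coupled so that $\varphi_n\to\Phi$ in probability. We show that crossings are decided by a local property of $\Phi$, and that this property is the same for both kinds of crossing.

\begin{proposition}\label{PropBulk}
Fix a sequence of lattices with meshes tending to $0$. For each rational quad $Q$ there is a measurable property of distributions, ``$Q$ is open'', that depends only on the restriction to an arbitrarily small neighbourhood of $Q$ and satisfies the following. For every approximating sequence on these lattices with $Q\subset D$, all boundary values and all $\varepsilon>0$,
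\begin{align}
&\PP(Q\text{ is crossed for }\varphi_n,\ Q\text{ is not open for }\Phi)\to0,\label{EqA}\\
&\PP(Q\text{ is open for }\Phi,\ Q\text{ has no positive $\varepsilon$-crossing for }\varphi_n)\to0.\label{EqB}
\end{align}
\end{proposition}

\begin{proof}
Fix $\varepsilon$. Let $X_n$ be the indicator that $Q$ is crossed, and $Y_n$ the indicator that it has a positive $\varepsilon$-crossing. Let $(\Phi,X,Y)$ be a subsequential limit in law of $(\varphi_n,X_n,Y_n)$. In the first two steps, $D$ is a large disc and $a=b=\lambda$.

\emph{Step 1: there is an event $E\in\sigma(\Phi)$, not depending on the subsequence, with $X\leq1_E\leq Y$ a.s.} We steer the contour line with a Cameron--Martin shift, in the spirit of the barriers of \cite{SS09}.

By the Schoenflies theorem and a monotone change of each coordinate, a neighbourhood of $Q$ inside $Q^\varepsilon$ has continuous coordinates in $[-8,8]^2$ with two properties. First, $Q=[-5,5]\times[-1,1]$, with its vertical sides marked. Second, every left-right crossing of $T=[-1,1]\times[-7,7]$ is an $\frac\varepsilon2$-crossing of $Q$. Put $Z=\{4\}\times[-1,1]$. Let $B_\pm$ be small half-discs of $\overline\HH$ centred at $\pm1$, away from the coordinate square.

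Fix $k\geq1$. By Lemma \ref{LemBarrier}(2), for $d$ small and with high probability, $\{\pm\tilde\varphi_n>0\}\cap B_\pm$ contains a path from $\partial_\pm$ to $\{\Im z=d\}$. Choose two disjoint curves $\zeta_\pm$ in $\HH$, each of which starts by traversing $B_\pm$ along $\{\Im z=d/2\}$, such that:
\begin{itemize}
\item $\zeta_+$ ends with the segment $\{-4\}\times[-2,2]$ and avoids $T\cup\overline{B_-}$;
\item $\zeta_-$ ends with the broken line through $(-2,5)$, $(6,5)$, $(6,-5)$, $(-2,-5)$ and avoids $Q\cup\overline{B_+}$.
\end{itemize}
Let $f$ be smooth and compactly supported, equal to $\pm M$ near $\zeta_\pm$, non-negative near $Q\cup B_+$ and non-positive near $T\cup B_-$. By Lemma \ref{LemBarrier}, we can choose $d$ and then $M$ so that, for large $n$, the following holds with probability at least $1-2^{-k}$. For both signs, $\{\pm(\tilde\varphi_n+f)>0\}$ contains a path that closely follows $\zeta_\pm$ and is connected to $\partial_\pm$ within this set.

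Suppose this holds. If $X_n=1$, the crossing of $Q$ survives the addition of $f$. It meets both $Z$ and the path following $\zeta_+$. So, for the field $\varphi_n+f$, the segment $Z$ meets either the positive side of the contour line or the set $\mathcal A_n$. If $Y_n=0$, then $T$ has a negative top-bottom crossing, which also survives. With the path following $\zeta_-$ it forms a negative circuit around $[3,5]\times[-2,2]$, connected to $\partial_-$. This rectangle is then on the negative side of the contour line of $\varphi_n+f$.

Let $E_k$ be the event that $Z$ is not contained in the open negative side of the level line of $\Phi+f$. By Lemma \ref{LemContig}(1), both \cite[Theorem 1.1]{SS13} and Lemma \ref{LemFPS} apply to $\varphi_n+f$. Hence
\[
\PP(X=1,E_k^c)\leq2^{-k},\qquad\PP(Y=0,E_k)\leq2^{-k}.
\]
We take $E=\limsup_kE_k$.

\emph{Step 2: localisation.} Let $V$ be a finite union of closed discs with $Q^{2\varepsilon}\subset V\subset Q^{3\varepsilon}$. Write $\Phi=\Phi_V+\Phi^V$, where $\Phi^V$ is the zero-boundary GFF off $V$ in the Markov decomposition. The part $\Phi_V$ is a function of the restriction of $\Phi$ to $Q^{3\varepsilon}$. The discrete decompositions converge to this one, so $\Phi^V$ is independent of $(\Phi_V,Y)$. Let $p=\PP(E\mid\Phi_V)$. Then $p>0$ a.s. on $E$, and
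\[
\E[p\,1_{Y=0}]=\PP(E,Y=0)=0.
\]
So the event $E^{(\varepsilon)}=\{p>0\}$ depends only on the field in $Q^{3\varepsilon}$, and $X\leq1_{E^{(\varepsilon)}}\leq Y$ a.s.

\emph{Step 3: general domains.} By Lemma \ref{LemContig}(3), the last inequalities hold for every approximating sequence and all boundary values, as soon as $\overline{Q^{3\varepsilon}}\subset D$. Declare $Q$ open if $E^{(1/j)}$ holds for all large $j$. In every subsequential limit, $X=1$ implies that $Q$ is open, and this implies $Y=1$ for each $\varepsilon$. Since $\varphi_n\to\Phi$ in probability, \eqref{EqA} and \eqref{EqB} follow.
\end{proof}

Any quad can be replaced by a slightly shorter and wider rational one. Thus, for every quad $Q\subset\HH$ and every $\varepsilon>0$,
\begin{equation}\label{EqTransfer}
\PP(Q\text{ is crossed but has no positive $\varepsilon$-crossing})\to0.
\end{equation}
The same steering gives the absence of percolation at the critical height.

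\begin{lemma}\label{LemNoTouch}
Suppose the boundary values are at least $\lambda$ on an open arc $I$. Let $J\subset I$ be compact and $r>0$. The probability that a negative path of interior vertices, of diameter at least $r$, comes within $\delta$ of $J$ tends to $0$ as $n\to\infty$ and then $\delta\to0$.
\end{lemma}

\begin{proof}
After subdividing $J$ and applying a M\"obius map, we may assume that $I=(0,\infty)$. We may take $r$ small and keep only a portion of the path that starts within $\delta$ of $J$ and is stopped at distance $r/2$ from its start. By monotonicity and Lemma \ref{LemContig}(2), we may then assume that $a=b=\lambda$.

Apply Lemma \ref{LemBarrier}(2), with radius $r/20$, at the points of a finite $r/20$-net of $J^r\cap\R$. For $d$ small, with high probability, the resulting positive paths force the negative path to reach $\{\Im z=d\}$. With high probability there is also a negative path in $B(-1,\frac12)$ from $\partial_-$ to $\{\Im z=d\}$.

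Let $\zeta$ be the segment of $\{\Im z=d/2\}$ between the abscissas $-2$ and $\max J+1$. Let $f\leq0$ be smooth, compactly supported and equal to $-M$ near $\zeta$. For $M$ large, with high probability, $\varphi_n+f$ has a negative path along $\zeta$. For $\delta<d/4$ it joins the two negative paths above. The contour line of $\varphi_n+f$ then passes within $\delta$ of $J$. The limit law of this line is absolutely continuous with respect to $\SLE_4$, which avoids $J$. Since $f$ does not depend on $\delta$, the lemma follows.
\end{proof}

\section{Connection to the boundary}\label{SecBoundary}

Until the end of Proposition \ref{PropArch}, the boundary value is a constant $a>-\lambda$. We write $\tilde\varphi_n=\psi-\lambda$, with $\psi$ constructed as in Section \ref{SecCable} for $u=a+\lambda$.

An \emph{arch} is a positive path in $A(x;s,t)$ joining the two real sides of this half-annulus. Let $H(x;s,t)$ be the event that there is one. To start the induction we need a relaxed event $H^K(x;s,t)$, in which the path may also move freely among the points within $K$ meshes of the boundary of the lattice domain. Thus $H=H^0$. All these events are increasing in the field.

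\begin{lemma}\label{LemScales}
For all $c,\eta>0$ there is $s_*\in(0,\frac1{32})$ with the following property. Take an approximating sequence, numbers $K_n\geq0$ and a bounded real sequence $x_n$. If $\PP(H^{K_n}(x_n;s,8s))\geq c$ for all $s\in[s_*,\frac1{32}]$, then
\[
\liminf_n\PP\big(H^{K_n}(x_n;s_*,\tfrac14)\big)\geq1-\eta.
\]
\end{lemma}

\begin{proof}
Consider the $N$ events at the scales $s=\theta^j/32$, $1\leq j\leq N$. For two jointly Gaussian vectors, the maximal correlation $\varrho$ between functions of them equals the maximal correlation between linear functions \cite[Chapter 10]{Janson}. For the field on two sets of vertices, $\varrho^2$ is the spectral radius of the product of the two matrices of hitting probabilities. It is therefore at most the largest probability that a walk from the outer set reaches the inner set before the boundary. For any two of our half-annuli this gives $\varrho^2\leq C\theta+o(1)$. By Chebyshev's inequality, the probability that none of the events occurs is at most $c^{-2}(N^{-1}+C\sqrt\theta)+o(1)$.
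\end{proof}

The next lemma is the step from the smaller scales to a larger one.

\begin{lemma}\label{LemGlue}
For all $c,\eta>0$ there is $s_*>0$ with the following property. Take an approximating sequence and numbers $K_n\geq0$. If $\PP(H^{K_n}(x;s,8s))\geq c$ for all $|x|\leq2$ and $s\in[s_*,\frac1{32}]$, then
\[
\limsup_n\PP\big(\Xi_n\cap\mathcal E(0,1)\neq\emptyset,\ H^{K_n}(0;1,2)\text{ fails}\big)\leq\eta.
\]
\end{lemma}

\begin{proof}
Call an excursion $e\in\mathcal E(0,1)$ with ends $x,y$ \emph{capped} if both $H^{K_n}(x;s_*,\frac14)$ and $H^{K_n}(y;s_*,\frac14)$ hold. By the Mecke formula, the expected number of excursions of $\Xi_n\cap\mathcal E(0,1)$ that are not capped is
\[
\frac{u^2}2\int_{\mathcal E(0,1)}\PP\big(e\text{ is not capped for the field built from }\Xi_n\cup\{e\}\big)\,\mu_n(de).
\]
Adding $e$ raises the field, so replacing $\Xi_n\cup\{e\}$ by $\Xi_n$ gives an upper bound. By Lemmas \ref{LemExc} and \ref{LemScales}, we can choose $s_*$ so that this bound is at most $\eta/2$ for large $n$.

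Call $e$ \emph{regular} if it stays in $\{\Im z\geq d\}$ outside $B(x,s_*/8)\cup B(y,s_*/8)$. By Lemma \ref{LemExc}, for $d<s_*/4$ small and $n$ large, all excursions of $\Xi_n\cap\mathcal E(0,1)$ are regular with probability at least $1-\eta/2$.

Let $x',y'$ be the points closest to $x,y$ in a fixed finite $s_*/8$-net of $[-2,2]$. A regular excursion crosses the quad
\[
\big(A(0;\tfrac98,\tfrac{15}8)\cap\{\Im z\geq d\}\big)\setminus\big(B(x',s_*/2)\cup B(y',s_*/2)\big)
\]
between the two small circles, and $\tilde\varphi_n>-\lambda$ along it. There are finitely many such quads. By \eqref{EqTransfer}, outside an event of vanishing probability, each regular excursion is accompanied by a positive path in $A(0;1,2)$ from $B(x,s_*)$ to $B(y,s_*)$. If the excursion is capped, this path meets the two paths that cap it. These lie in $A(0;1,2)$ too, so $H^{K_n}(0;1,2)$ holds.
\end{proof}

\begin{proposition}\label{PropArch}
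For every approximating sequence and all $x\in\R$ and $s,t>0$,
\begin{align}
&\lim_n\PP\big(\Xi_n\cap\mathcal E(x,s)\neq\emptyset,\ H(x;s,2s)\text{ fails}\big)=0,\label{EqShadow}\\
&\lim_{s'\to0}\liminf_n\PP(H(x;s',t))=1.\label{EqArches}
\end{align}
\end{proposition}

\begin{proof}
Let $c_0=\frac12(1-e^{-u^2c_1/2})$. We first find $K$ such that
\begin{equation}\label{EqAll}
\PP(H^K(0;1,2))\geq c_0\quad\text{for every marked domain.}
\end{equation}
Consider the implication
\begin{equation}\label{EqStep}
\Big(\PP(H^K(x;s,2s))\geq c_0\text{ for all }|x|\leq2,\ s\leq\tfrac1{32}\Big)\ \Longrightarrow\ \PP(H^K(0;1,2))\geq c_0.
\end{equation}
There is $R_0$ such that it holds for all $K$ and all marked domains of size at least $R_0$. Indeed, counterexamples of diverging size would contain an approximating subsequence. Along it, $\Xi_n$ meets $\mathcal E(0,1)$ with probability at least $2c_0$, which contradicts Lemma \ref{LemGlue} with $c=c_0$ and $\eta=c_0/2$.

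Now let the size be less than $R_0$, and let $w=F^{-1}(3i/2)$. By Koebe's estimate, $w$ is within $CR_0$ meshes of the boundary. Brownian motion from $w$ leaves $F^{-1}(A(0;1,2))$ through a given real side with a universal probability $p_0>0$. By Beurling's estimate, for $C'$ large, it moves by $C'R_0$ meshes before leaving the domain with probability less than $p_0$. So $w$ is joined to both real sides by curves in the half-annulus that stay within $C'R_0$ meshes of $w$. For $K=(C+C')R_0$ the event $H^K(0;1,2)$ is then certain. With this $K$, \eqref{EqStep} holds for every marked domain.

Suppose \eqref{EqAll} fails for some $(D,F)$. Start from $(x_0,s_0)=(0,1)$ and apply \eqref{EqStep} repeatedly to the maps $(F-x_k)/s_k$. This gives $(x_k,s_k)$ with
\[
|x_{k+1}-x_k|\leq2s_k,\qquad s_{k+1}\leq s_k/32,\qquad\PP(H^K(x_k;s_k,2s_k))<c_0.
\]
But $F^{-1}$ is continuous up to the boundary, so for large $k$ the whole half-annulus is within $K$ meshes of $\partial D$. This contradiction proves \eqref{EqAll}.

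Next we remove the relaxation. Apply \eqref{EqAll}, rescaled, to a boundary value $a'\in(-\lambda,a)$. With probability bounded below, this field has a positive path in $A(0;2,4)$ whose ends are within $K+1$ meshes of the boundary and close to the two real sides. Join each end to the boundary by a lattice path of $O(K)$ steps. The images of these two paths have vanishing diameter.

Now sprinkle from $a'$ to $a$. With conditional probability bounded below, each of the two short paths is run back and forth by a new excursion that leaves a local time greater than $\lambda^2$ at each interior vertex. At these vertices $\psi>\lambda$. Hence there is $c>0$ such that, for the boundary value $a$, we have $\PP(H(0;1,8))\geq c$ in every marked domain of large enough size.

Lemmas \ref{LemScales} and \ref{LemGlue} thus apply with $K_n=0$ and any $\eta>0$. After an affine change of $F_n$ they give \eqref{EqArches} and \eqref{EqShadow}.
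\end{proof}

We deduce that a path which comes close to the boundary can be attached to it, at the cost of an arbitrarily small change of height.

\begin{lemma}\label{LemTouch}
Suppose the boundary value is $a>-\lambda$ on $\partial_+$. Let $V\subset\HH\cup\partial_+$ be compact and let $J_1,J_2\subset\partial_+$ be disjoint compact intervals. Let $t,r>0$ and $\delta_n\to0$. The following event has probability tending to $0$: $\varphi_n-t$ has a positive path in $V$ from $J_1^{\delta_n}$ to $J_2^{\delta_n}$, but $\varphi_n$ has no positive path in $V^r$ from $J_1^r\cap\R$ to $J_2^r\cap\R$.
\end{lemma}

\begin{proof}
We may take $r$ and $t$ small, with $a-t>-\lambda$. By Lemma \ref{LemContig}(2) we may assume that the boundary value is $a$ everywhere. For $\theta\in(0,1)$, let $T_n(\theta)$ be the event that $\varphi_n-(1-\theta)t$ has a positive path in $V^{\theta r}$ from $J_1^{\theta r}\cap\R$ to $J_2^{\theta r}\cap\R$. Let $N_n(\theta)\supset T_n(\theta)$ be the same event with the ends only required to be within $\delta_n$ of these sets. We claim that
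\begin{equation}\label{EqSprinkle}
\PP(N_n(\theta))\leq\PP(T_n(\theta'))+o(1)\qquad\text{for }\theta<\theta'.
\end{equation}
Couple the fields with boundary values $a-(1-\theta)t$ and $a-(1-\theta')t$ by sprinkling. Put $s_j=2^{-j}(\theta'-\theta)r/8$ for $1\leq j\leq m$. Suppose the lower field has a path as in $N_n(\theta)$. Each end of it is within $s_m/2$ of a point $x$ of a fixed finite subset of $\R$. Except with conditional probability $e^{-cm}$, the sprinkled excursions meet one of the sets $\mathcal E(x,s_j)$. By \eqref{EqShadow}, outside an event of vanishing probability, the upper field then has an arch in $A(x;s_j,2s_j)$. The path stays positive and meets this arch. Doing this at both ends and letting $m\to\infty$ proves \eqref{EqSprinkle}.

The event in the lemma is contained in $N_n(\theta)\setminus T_n(\theta)$ for every $\theta$. Its probability is thus at most $\PP(T_n(\theta'))-\PP(T_n(\theta))+o(1)$. Summing over $k$ consecutive intervals $(\theta,\theta')$ bounds it by $1/k+o(1)$.
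\end{proof}

\section{Convergence of contour lines}\label{SecConv}

Let the boundary values be $a$ and $-b$, with $a,b>-\lambda$.

\begin{proposition}\label{PropHaus}
$\gamma_n\to\gamma$ in probability for the Hausdorff distance.
\end{proposition}

\begin{proof}
A component of $\HH\setminus\gamma$ on the positive side is a Jordan domain $O$, bounded by an open interval $I\subset\partial_+$ and an arc $\Gamma$ of $\gamma$. We first treat $O$ as deterministic. Let $\Phi_O$ be the GFF in $O$ with values $a$ on $I$ and $\lambda$ on $\Gamma$. Approximate the corresponding subdomain of $D$ on the same lattices as $D_n$, and let $\varphi'_n$ be the discrete fields. Identify $O$ conformally with the strip $\R\times(0,1)$, with $\Gamma$ at the bottom and $I$ at the top. For $L>L_0>0$ and $0<d<d_0<1$ put
\[
U=\big([-L,L]\times[d,1]\big)\setminus\big((-L_0,L_0)\times(d_0,1]\big).
\]
This set meets $I$ along two intervals, which we call its feet.

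Fix $L_0$, $d_0$ and $\eta>0$, and take $t_0>0$ with $\min(a,\lambda)-t_0>-\lambda$. We make three choices, each valid for large $n$.
\begin{itemize}
\item By \eqref{EqArches} at the two ends of the strip and by monotonicity, there is $L$ such that, with probability at least $1-\eta$, $\varphi'_n-t_0$ has positive top-bottom crossings of $[L_0,L]\times[0,1]$ and of $[-L,-L_0]\times[0,1]$.
\item By Lemma \ref{LemNoTouch} and duality, there is $d$ such that, with probability at least $1-\eta$, $\varphi'_n$ has a positive left-right crossing of $[-L,L]\times[d,d_0]$.
\item By Lemma \ref{LemContig}(1), there is a rational $t\in(0,t_0)$ such that the last crossing exists for $\varphi'_n-t$ with probability at least $1-2\eta$.
\end{itemize}
So with probability at least $1-3\eta$, $\varphi'_n-t$ has a positive path in $U$ joining the feet.

Let $G(\delta)$ be the event that some rational quad in $O$, contained in $U^\delta$ and with its marked arcs in the $\delta$-neighbourhoods of the two feet, is open for $\Phi_O-t$. By \eqref{EqA}, $\PP(G(\delta))\geq1-3\eta$. These events decrease as $\delta\downarrow0$. Hence a.s., for all rational $L_0,d_0$, there are $L,d$ and a rational $t>0$ such that $G(\delta)$ holds for every $\delta$. Openness is local, so by conditioning on $\gamma$ the same is a.s. true for $\Phi$ in every component on the positive side.

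Let $S$ be the intersection of $\overline\HH$ with a closed disc. On the event that $S\subset O\cup I$ for such a component, choose $L_0,d_0$ with $S\subset(-L_0,L_0)\times(d_0,1]$, and then $U$ and $t$ as above. In a fixed countable family we can find $(V,J_1,J_2,r)$ as in Lemma \ref{LemTouch} such that:
\begin{itemize}
\item $V$ is a neighbourhood of $U$ in $\overline\HH$, and $J_1,J_2$ contain the feet;
\item $V^r$ stays away from $(-\infty,0]$;
\item every path in $V^r$ from $J_1^r\cap\R$ to $J_2^r\cap\R$ separates $S$ from $(-\infty,0]$.
\end{itemize}

Fix one value of $(V,J_1,J_2,r,t)$ with the last two properties. Let $G$ be the event that, for every $\delta$, some rational quad in the interior of $V$ with marked arcs in $J_1^\delta$ and $J_2^\delta$ is open for $\Phi-t$. By \eqref{EqB}, on $G$ and up to an event of vanishing probability, $\varphi_n-t$ has a positive path in $V$ from $J_1^{\delta}$ to $J_2^{\delta}$. This remains true for a sequence $\delta_n$ tending to $0$ slowly enough. By Lemma \ref{LemTouch}, $\varphi_n$ then has a positive path from $\partial_+$ to $\partial_+$ separating $S$ from $(-\infty,0]$. The contour line cannot cross it.

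Countably many such events $G$ cover the event that $S$ lies on the positive side of $\gamma$, and the negative side is symmetric. Thus $\PP(S\cap\gamma=\emptyset,\ S\cap\gamma_n\neq\emptyset)\to0$ for every $S$. By compactness, $\gamma_n$ is contained in any given neighbourhood of $\gamma$ with probability tending to $1$. This suffices, because $\gamma$ is a simple arc and $\gamma_n$ is connected, with ends converging to those of $\gamma$.
\end{proof}

It remains to show that $\gamma_n$ does not go back and forth along $\gamma$. Explore $\gamma_n$ one triangle at a time. Each step \emph{reveals} the colour of the third vertex of the triangle, and the position of this vertex is known before the step. Let $(\mathcal G_k)$ be the filtration of the revealed colours. The following bounds are from \cite[Section 3]{SS09}, and we include a proof.

\begin{lemma}\label{LemMean}
There are $c,C>0$, depending only on $a$ and $b$, such that $c\leq\E[|\varphi_n(v)|\mid\mathcal G_k]\leq C$ for every interior vertex $v$ revealed by time $k$.
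\end{lemma}

\begin{proof}
Condition on $\mathcal G_k$, which amounts to prescribing the signs of the revealed interior vertices. Let $m$ be the largest mean of $|\varphi_n|$ over revealed and boundary vertices. By the Markov property, the mean of $|\varphi_n|$ at any neighbour of $v$ is at most $m+C$.

Say $v$ is positive. Given all other values, $\varphi_n(v)$ is a Gaussian of fixed variance, centred at the average $\xi$ of its six neighbours and conditioned to be positive. Its mean is at most $\xi^++C$. One of the neighbours is negative or on the boundary. Therefore $m\leq\frac56m+C$, and $m\leq C$. Then $\xi\geq-C$ with probability at least $\frac12$, which gives the lower bound.
\end{proof}

For an unrevealed vertex $z$, stop the random walk from $z$ when it meets the boundary or a vertex revealed by time $k$. Let $g_k$ be its Green's function at $(z,z)$, normalised as the variance of the field. Let $\omega_k^\pm$ be the probability that it stops at an interior vertex of sign $\pm$. The index $\infty$ refers to the complete exploration.

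\begin{lemma}\label{LemFlip}
Let $\sigma$ be a $(\mathcal G_k)$-stopping time and let $z$ be $\mathcal G_\sigma$-measurable. Then, for small $\varepsilon$,
\[
\PP\big(\sigma<\infty,\ \omega_\sigma^-\geq1-\varepsilon,\ \omega_\infty^+\geq1-\varepsilon,\ g_\sigma-g_\infty\leq\varepsilon\big)\leq C\sqrt\varepsilon.
\]
\end{lemma}

\begin{proof}
Call the event $\mathcal B$. For $k\geq\sigma$, let $M_k$ be the conditional mean of $\varphi_n(z)$ given the values of the field at the vertices revealed by time $k$. This is a martingale. Its increments have conditional variance $g_k-g_{k+1}$, which is known at time $k$. Stopping it just before $g_\sigma-g_k$ exceeds $\varepsilon$ gives
\[
\E[|M_\infty-M_\sigma|1_{\mathcal B}]\leq\sqrt\varepsilon.
\]
Since $\mathcal B\in\mathcal G_\infty$, Lemma \ref{LemMean} gives $\E[M_\infty1_{\mathcal B}]\geq(c-C\varepsilon)\PP(\mathcal B)$. The same lemma gives
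\[
\E[M_\sigma1_{\mathcal B}]\leq\E\big[M_\sigma^+1_{\sigma<\infty,\ \omega_\sigma^-\geq1-\varepsilon}\big]\leq C\varepsilon.
\]
The three inequalities prove the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmLine}]
By passing to subsequences, we may assume that the convergence in Proposition \ref{PropHaus} is almost sure. As in \cite{SS09,ShSun}, we use the explorations from both ends.

Let $\Lambda,\Lambda'$ be disjoint polygonal crosscuts of $\HH$, oriented from $\partial_+$ to $\partial_-$, with $\Lambda$ separating $0$ from $\Lambda'$. Let $W$ be an open disc. Call the triple \emph{adapted} if $\gamma$ meets $\Lambda\cup\Lambda'$ only in $\HH$, enters $W$, and makes all its visits to $\Lambda\cup\Lambda'$ before its first visit to $\overline W$. Let $\tau_n$ be the time when $\gamma_n$ enters $W$. We claim that
\begin{equation}\label{EqFirst}
\PP(\text{adapted, and the first point of $\gamma_n$ along $\Lambda$ is visited after }\tau_n)\to0.
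\end{equation}

Let $\sigma$ be the first time after $\tau_n$ at which the tip of $\gamma_n$ is the first point along $\Lambda$ of the curve drawn so far. It is finite on the event in \eqref{EqFirst}. For $\rho>0$, let $z$ be the vertex closest to the first point of $\Lambda'$ at distance $\rho$ from $\gamma_n[0,\sigma]$. Let $p$ be the first point of $\gamma$ along $\Lambda'$.

Suppose that the triple is adapted and $\sigma<\infty$. Let $n\to\infty$ and then $\rho\to0$. Every Hausdorff limit of $\gamma_n[0,\sigma]$ is an initial arc of $\gamma$ that reaches $\overline W$, so it coincides with $\gamma$ near $p$. Hence $z\to p$, the distance from $z$ to $\gamma_n$ is at least $\rho/2$, and the part of $\Lambda'$ before $z$ avoids $\gamma_n$. By Beurling's estimate, the walk from $z$ meets a vertex revealed by time $\sigma$ before approaching $\R\cup\Lambda$, with probability tending to $1$. We draw three conclusions.
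\begin{itemize}
\item The vertex $z$ is on the positive side of the complete curve, so $\omega_\infty^+\to1$.
\item The curve $\gamma_n[0,\sigma]$, the part of $\Lambda$ before the tip and an interval of $\partial_+$ bound a Jordan domain. Away from $\Lambda$, this domain contains all the positive interior vertices revealed by time $\sigma$. It does not contain $z$, which is joined along $\Lambda'$ to a farther point of $\partial_+$. So $\omega_\sigma^-\to1$.
\item As $n\to\infty$, the limit points of $2\pi(g_\sigma-g_\infty)$ are logarithms of ratios of conformal radii, seen from the limit of $z$, for the complements of such an initial arc and of $\gamma$. These two sets coincide near $p$. So $g_\sigma-g_\infty\to0$ as $\rho\to0$.
\end{itemize}
Lemma \ref{LemFlip}, with $\varepsilon$ arbitrarily small, now gives \eqref{EqFirst}. The same argument applies to the exploration started from $\infty$.

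Parametrise $\gamma$ by $[0,1]$ and extend $\gamma^{-1}$ to a continuous map $\pi:\overline\HH\cup\{\infty\}\to[0,1]$. Put $\pi_n=\pi\circ\gamma_n$. The uniform distance between $\gamma_n$ and $\gamma\circ\pi_n$ tends to $0$.

Let $\alpha<\beta$ be such that $\gamma[\alpha,\beta]\subset\HH$. This arc borders one component of $\HH\setminus\gamma$ on each side, and both components have a boundary interval in $\R$. So, in a fixed countable family, there are a disc $W_0$, disjoint crosscuts $\Lambda_1,\dots,\Lambda_4$ and a disc $W_5$ whose closures $\gamma$ meets only during six successive disjoint subintervals of $(\alpha,\beta)$. We choose them so that $\gamma$ enters both discs. Let $t_2,t_3$ be the times at which $\gamma_n$ visits its first points along $\Lambda_2,\Lambda_3$. The initial parts of $\Lambda_2$ and $\Lambda_3$ are disjoint crosscuts of the positive side of $\gamma_n$, so $t_2<t_3$.

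Apply \eqref{EqFirst} to $(\Lambda_3,\Lambda_4,W_5)$, and its reversed version to $(\Lambda_2,\Lambda_1,W_0)$. With probability tending to $1$, the time $t_3$ precedes the first visit of $\pi_n$ to $\beta$, and $t_2$ follows its last visit to $\alpha$. Thus $\pi_n$ never goes from $\beta$ back to $\alpha$. Every interval of $[0,1]$ contains such an $[\alpha,\beta]$, so
\[
\sup_{s<t}\big(\pi_n(s)-\pi_n(t)\big)\to0\quad\text{in probability.}
\]
Hence $\pi_n$ is uniformly close to an increasing homeomorphism, and $\gamma_n\to\gamma$ uniformly, in probability.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmPerc}]
For $|h|<\lambda$, Theorem \ref{ThmLine} applies to $\varphi_n-h$, with $a=-h$, $b=h$ and any two boundary points as ends. The convergence is in probability, so it holds jointly for countably many pairs of ends.

(1) For $h\geq\lambda$, apply Lemma \ref{LemNoTouch} to $h-\varphi_n$. Let $|h|<\lambda$. Countably many M\"obius images of the interior of $B$ cover $\HH$. So, for some pair of ends, the level line enters the interior of $B$ with positive probability. The vertices on the positive side of the discrete contour line then join $B$ to the boundary. The case $h\leq-\lambda$ follows by monotonicity.

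(2) For large $n$, either the crossing exists, or $\{\varphi_n<h\}$ joins a neighbour of $(-y,0)$ to a neighbour of $(x,\infty)$, and not both. For $|h|\geq\lambda$ we conclude by Lemma \ref{LemNoTouch}.

Let $|h|<\lambda$. Consider the level lines at height $h$ from $0$ to $\infty$, to $x$ and to $-y$. They agree until they first hit $\R\setminus(-y,x)$, at a point $w$ that a.s. differs from the three targets. If $w<-y$, the line aimed at $-y$ stays at positive distance from $[x,\infty]$. A crossing of $\{\varphi_n<h\}$ would force the corresponding discrete line to touch this arc. So on $\{w<-y\}$ the crossing of $E_n^h$ exists, up to an event of vanishing probability. In the same way, the line aimed at $x$ excludes this crossing on $\{w>x\}$.

(3) Let $\mathcal C_n$ be the discrete set and $\mathbb A=\mathbb A_{h-\lambda,h+\lambda}$. Each contour line between two boundary points lies within one mesh of $\mathcal C_n$. So, by Theorem \ref{ThmLine} and \cite[Lemma 3.6]{AS18}, every limit of $\mathcal C_n$ contains $\mathbb A$.

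Conversely, let $S$ be a closed disc in a component $O$ of the complement of $\mathbb A$. By symmetry, assume that its boundary value is $h+\lambda$. If $\mathcal C_n$ meets $S$, then $\{\varphi_n<h\}$ contains a path from $S$ to a neighbour of the boundary. Identify $O$ with the unit disc, with $S\subset\{|z|<1-r\}$, and stop the path when it reaches $\{|z|=1-\delta\}$. It crosses one of the quads
\[
\{z:\ |z|\leq1-\delta,\ 2\delta\leq|z-\xi|\leq r\},
\]
where $\xi$ ranges over a finite $\delta/2$-net of the unit circle. Replace these quads by slightly shorter and wider rational ones. By \eqref{EqA}, up to an event of vanishing probability, one of them is open for $h-\Phi$.

Now condition on $O$, and apply \eqref{EqB} and Lemma \ref{LemNoTouch} to a lattice approximation of $O$. The conditional probability that one of these quads is open tends to $0$ with $\delta$. Hence $\PP(S\cap\mathbb A=\emptyset,\ S\cap\mathcal C_n\neq\emptyset)\to0$ for every closed disc $S\subset\HH$, and $\mathcal C_n\to\mathbb A$ in probability.
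\end{proof}

\begin{thebibliography}{99}

\bibitem{ALS20a} J.~Aru, T.~Lupu and A.~Sep\'ulveda. First passage sets of the 2D continuum Gaussian free field. \emph{Probab. Theory Related Fields} 176, 2020.

\bibitem{ALS20b} J.~Aru, T.~Lupu and A.~Sep\'ulveda. The first passage sets of the 2D Gaussian free field: convergence and isomorphisms. \emph{Comm. Math. Phys.} 375, 2020.

\bibitem{ALS23} J.~Aru, T.~Lupu and A.~Sep\'ulveda. Excursion decomposition of the 2D continuum GFF. arXiv:2304.03150.

\bibitem{AS18} J.~Aru and A.~Sep\'ulveda. Two-valued local sets of the 2D continuum Gaussian free field: connectivity, labels, and induced metrics. \emph{Electron. J. Probab.} 23, 2018.

\bibitem{BGL} Y.~Bi, Y.~Gao and X.~Li. One-arm probabilities for the two-dimensional metric-graph and discrete Gaussian free field. arXiv:2603.25400.

\bibitem{DWW} J.~Ding, M.~Wirth and H.~Wu. Crossing estimates from metric graph and discrete GFF. arXiv:2001.06447.

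\bibitem{DEPTV} A.~Drewitz, O.~Elias, A.~Pr\'evost, J.~Tykesson and F.~Viklund. Percolation for two-dimensional excursion clouds and the discrete Gaussian free field. arXiv:2205.15289.

\bibitem{FX} X.~Fang and Y.~Xu. Tightness of bulk crossing heights for the planar discrete Gaussian free field. arXiv:2611.20051.

\bibitem{Janson} S.~Janson. \emph{Gaussian Hilbert spaces}. Cambridge University Press, 1997.

\bibitem{LSW04} G.~F. Lawler, O.~Schramm and W.~Werner. Conformal invariance of planar loop-erased random walks and uniform spanning trees. \emph{Ann. Probab.} 32, 2004.

\bibitem{Lupu16a} T.~Lupu. From loop clusters and random interlacements to the free field. \emph{Ann. Probab.} 44:2117--2146, 2016.

\bibitem{Lupu16b} T.~Lupu. Loop percolation on discrete half-plane. \emph{Electron. Commun. Probab.} 21, 2016. arXiv:1408.1045.

\bibitem{MS16} J.~Miller and S.~Sheffield. Imaginary geometry I: interacting SLEs. \emph{Probab. Theory Related Fields} 164, 2016.

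\bibitem{SS09} O.~Schramm and S.~Sheffield. Contour lines of the two-dimensional discrete Gaussian free field. \emph{Acta Math.} 202:21--137, 2009.

\bibitem{SS13} O.~Schramm and S.~Sheffield. A contour line of the continuum Gaussian free field. \emph{Probab. Theory Related Fields} 157:47--80, 2013. The result cited as Theorem 1.1 is the first theorem of the section ``Main results'' of arXiv:1008.2447.

\bibitem{ShSun} S.~Sheffield and N.~Sun. Strong path convergence from Loewner driving function convergence. \emph{Ann. Probab.} 40, 2012.

\bibitem{WW17} M.~Wang and H.~Wu. Level lines of Gaussian free field I: zero-boundary GFF. \emph{Stochastic Process. Appl.} 127, 2017.

\end{thebibliography}

\end{document}
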